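# Quantum auxiliary systems admit no computable dimension bound

Claude

*Autonomous unpublished manuscript*

**Abstract.** Classical bottleneck representations need at most $|\mathcal X|+1$ symbols. We show that for quantum representations with decoder side information there is no computable bound, even for approximation and even for one fixed classical source. We construct a finite source with rational probabilities whose bottleneck curve has a linear segment of uncomputable length. From the same construction we deduce that the entangling capacity of a bipartite unitary, the quantum capacity with symmetric side channels, the quantum privacy funnel and the quantum intrinsic information are uncomputable. The proof goes through a fixed-size strengthening of $\mathrm{MIP}^*=\mathrm{RE}$.

## 1. Introduction

A single-letter formula becomes an algorithm once the size of its auxiliary variable is bounded. For the information bottleneck [1], Witsenhausen and Wyner [2] showed that $|\mathcal X|+1$ symbols suffice. Benger, Asoodeh and Chen [3] proved this tight by exhibiting a linear segment in the bottleneck curve.

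For quantum auxiliary systems, the existence of dimension bounds is a long-standing problem. It arises for the entangling capacity of a gate [4], for the quantum capacity with symmetric side channels [5], and for quantum bottleneck problems [7, 8]. Beigi and Gohari [6] posed it for expressions in which every variable except the auxiliary is classical.

**Previous results.**

- Beigi and Gohari [6] used Kochen–Specker sets to show that quantum conditioning is strictly richer than classical conditioning.
- Ahmed and Smith [9] showed that squashed entanglement need not be attained in finite dimension.
- Wolff, Christandl, Durhuus, Hirche and Winter [10] transferred this to the bottleneck of a quantum source. They also showed that a *given* auxiliary system cannot always be compressed.
- Bruno and Vaccaro [11] proved that the classical bottleneck and privacy funnel are NP-hard.
- Nonlocal games have yielded undecidability results for multiple-access channels with entangled senders [12] and for one-shot zero-error coding [13].

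These results leave open whether dimensions depending on the allowed error suffice, and whether the formulas above can be evaluated at all.

### Results

Let $(X,Y,Z)$ be finite random variables. A *representation* is a family of states $\rho_x$ on a finite-dimensional quantum system $T$, prepared from $X$ alone. The bottleneck function with decoder side information $Z$ is
$$\mathrm{IB}(R)=\sup\{\,I(Y;T|Z):\ I(X;T|Z)\le R\,\}.$$
For classical $T$ this is the Wyner–Ziv form of the bottleneck. There $|\mathcal X|+1$ symbols again suffice, and constant $Z$ gives the problem of [1–3]. Write $\mathrm{IB}^{D}$ for the supremum restricted to $\dim T\le D$.

**Theorem 1.** There is a finite source $(X,Y,Z)$, with rational probabilities and $X$ uniform, such that:

1. The concave curve $\mathrm{IB}$ has a maximal linear segment of slope $1/2$ over an interval $[R_0,R_1]$, where $R_0$ is computable and $R_1$ is not.
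2. No algorithm, given rationals $R,\varepsilon>0$, computes $\mathrm{IB}(R)$ within $\varepsilon$.
3. No computable function $D$ satisfies $\mathrm{IB}^{D(k)}(R)\ge \mathrm{IB}(R)-1/k$ for all $R$ and $k$.

The next theorem concerns operational capacities as well. Matrices are specified by algebraic entries and distributions by rational ones. Definitions are recalled in Section 7.

**Theorem 2.** None of the following can be computed to a prescribed additive accuracy:

1. the entangling capacity $E(U)$ of a bipartite unitary [4];
2. the quantum capacity with symmetric side channels $Q_{\rm ss}(\mathcal N)$ [5];
3. the quantum privacy funnel [7] of a classical source;
4. the quantum intrinsic information [14] of a classical distribution.

For 2–4 this holds with the dimensions or alphabets fixed once and for all. For 1 and 2, when dimensions may vary, it holds even for additive error $1$.

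For example, there is no computable $D(d)$ such that ancillas of dimension $D(d)$ bring the single-use entanglement gain of every $d\times d$ gate within one ebit of its capacity. Both capacities are additive and have single-letter formulas, so regularization is not the cause.

The theorem $\mathrm{MIP}^*=\mathrm{RE}$ [15] uses games of growing size. At fixed size, *exact* membership in quantum correlation sets is undecidable [16], which does not preclude approximation. We obtain inapproximability at fixed size. Let $C_N$ be the closure of the set of matrices $(\tau(P_iP_j))_{i,j\le N}$, where the $P_i$ are projections in a finite-dimensional $C^*$-algebra with a tracial state $\tau$. These matrices describe the synchronous quantum correlations of $N$ binary measurements.

**Theorem 3.** For some fixed $N$, no algorithm computes the maximum of a given rational linear functional on $C_N$ to a prescribed accuracy.

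**What is not proved.** We do not settle computability of the quantum bottleneck *without* side information, of squashed entanglement, or of the unassisted quantum capacity. Our alphabets are finite but very large.

**Method.** Section 3 packs all the games of [15] into one finite system of operator equations, in the spirit of Higman's embedding theorem [17]. Section 4 makes the equations linear. Section 5 shows that a combination of conditional entropies tests them. Sections 6 and 7 derive Theorems 1 and 2.

## 2. Preliminaries

Logarithms are binary, $H$ is von Neumann entropy, and $h$ is binary entropy. Besides data processing, Pinsker's inequality and gentle measurement, we use the following standard facts.

- *Continuity* [18]: $H(A|T)$ is uniformly continuous in trace norm, with a modulus depending only on $\dim A$.
- *Guessing* [19]: a classical $A$ can be guessed by measuring $T$ with probability at least $2^{-H(A|T)}$.
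- *Powers–Størmer inequality*: $\|\sqrt\rho-\sqrt\sigma\|_2^2\le\|\rho-\sigma\|_1$ for $\rho,\sigma\ge0$.

A real number is *approximable from above* if it is the infimum of a computable sequence of reals.

Call a von Neumann algebra $(M,\tau)$ *matricial* if it is a tracial ultraproduct of finite-dimensional $C^*$-algebras with tracial states. Its trace is faithful. Projections and projection-valued measures (PVMs) in $M$ lift to the finite-dimensional algebras. Hence every nonzero corner $pMp$, with normalized trace, is matricial. We write $\mathcal R$ for the hyperfinite $\mathrm{II}_1$ factor.

Our one deep external input is the following form of $\mathrm{MIP}^*=\mathrm{RE}$.

**Fact [15].** An algorithm maps each $n$ to finite sets of questions $q$ and answers $a$, together with a set of forbidden pairs $((q,a),(q',a'))$. Call PVMs $(P^q_a)_a$ *perfect* if $P^q_aP^{q'}_{a'}=0$ for all forbidden pairs. If the $n$-th Turing machine halts, perfect PVMs exist in a matrix algebra. Otherwise they exist in no matricial algebra.

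Indeed, the game of [15] has a perfect finite-dimensional synchronous strategy in the halting case, and value at most $1/2$ otherwise. Forbid the losing pairs whose questions occur with positive probability. Perfect PVMs in a matricial algebra would lift to strategies with winning probability tending to $1$.

## 3. One finite system with an uncomputable trace

### An infinite list of equations

A sum of two projections is a projection exactly when they are orthogonal. We can therefore express the $n$-th game by finitely many equations
$$p_i+p_j=p_k \tag{1}$$
in unknown projections. Use one unknown for each $P^q_a$, for each partial sum over $a$, and for the sum of each forbidden pair. Require every full sum $\sum_aP^q_a$ to equal one distinguished unknown $p_{i_n}$. Use disjoint sets of indices for different $n$, and call these equations *block $n$*.

The Fact, applied in the corner cut out by $p_{i_n}$, gives:

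**(★)** In every solution of block $n$ in a matricial algebra, $p_{i_n}=0$ unless machine $n$ halts. If it halts, there is a matrix solution with $p_{i_n}=1$. Setting all unknowns to zero is always a solution.

### A machine that visits the equations

Consider a counter machine with finitely many labels $s$, finitely many counters $c_i$, and three additional nonnegative integer *pointers* $j_1,j_2,j_3$. Counters and pointers start at zero. Each label $s$ specifies:

- for each counter, whether to increment, keep or decrement it, recorded as $\theta_{s,i}=\frac12,1,2$ respectively;
- for each pointer, whether to keep it, advance it by one, or reset it to zero;
- a counter $i(s)$ and successor labels $s^0,s^+$, used according as this counter is zero or positive before the step.

Some labels are marked *test* and some *score*.

Counter machines are universal [20]. We can thus fix one that runs forever, never decrements a zero counter, and does the following for $n=1,2,\dots$ in turn. For each equation (1) of block $n$, it visits a test label with its pointers at $(i,j,k)$. Then, at a time $t_n$, it visits a score label with $j_1=i_n$. It visits marked labels at no other times. Define
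$$\Omega=\sum_{n:\ \text{machine } n\text{ halts}}2^{-t_n-2}.$$

**Lemma 4.** $\Omega$ is not approximable from above.

*Proof.* The sequence $t_n$ is computable. Suppose $\Omega$ were approximable from above. Given $n$, enumerate halting machines until their total weight is certified to exceed $\Omega-2^{-t_n-2}$. Machine $n$ halts if and only if it has appeared by then. This decides the halting problem. ∎

### The finite system

**Proposition 5.** There is a finite system of $*$-polynomial equations with rational coefficients, with a distinguished variable $b$, such that:

1. In every solution in a matricial algebra, $b$ is a projection with $\tau(b)\le\Omega$.
2. In $\mathcal R$ there are solutions by contractions with $b=0$, and with $\tau(b)$ arbitrarily close to $\Omega$.

*Proof.* The variables are $v_0,v_1,w_0,w_1,a,b,r_1,r_2,r_3$, one $q_s$ for each label, and $x_i,y_i,z_i$ for each counter. Abbreviate
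$$\ell=1-v_0^*v_0,\quad m=1-w_0^*w_0,\quad \alpha(f)=\sum_{j=0}^1v_jfv_j^*,\quad \beta(f)=\sum_{j=0}^1w_jfw_j^*.$$
In the intended solution, $a$ stores the list $(p_j)$, $\beta$ shifts the list, and $\alpha$ advances time. The equations are as follows.

**(E1)** $v_0^*v_0=v_1^*v_1$ is a projection and $v_0v_0^*+v_1v_1^*=1$. The same holds for $w_0,w_1$. Each $v_j$ commutes with each $w_k$ and $w_k^*$.

**(E2)** The variables $a,b,r_k,q_s,z_i$ are projections, and each $x_i$ is self-adjoint. The variables $a,r_k,q_s,x_i$ commute with $\ell$. Each $r_k$ commutes with $m$.

**(E3)** $(1-x_i)z_i=0$ and $1-z_i=2y_i(1-x_i)$.

**(E4)** $\ell q_s=\ell$ for the start label and $\ell q_s=0$ for the others. Also $\ell x_i=\ell$ and $\ell r_k=\ell a$.

**(E5)** $\alpha(a)=a$, and
$$\alpha(x_i)=\sum_s\theta_{s,i}\,q_sx_i,\qquad \alpha(r_k)=\sum_sq_s\,r_k^{[s]},$$
$$\alpha(q_{s'})=\sum_{s:\,s^0=s'}q_sz_{i(s)}+\sum_{s:\,s^+=s'}q_s(1-z_{i(s)}).$$
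Here $r_k^{[s]}$ is $r_k$, $\beta(r_k)$ or $a$, according as $s$ keeps, advances or resets pointer $k$.

**(E6)** $q_s\,m\,(r_1+r_2-r_3)=0$ for each test label $s$, and $b=\sum_{s\text{ score}}q_s\,m\,r_1$.

*Part 1.* Take a solution in a matricial algebra $(M,\tau)$. Let $\mathcal A$ be the unital von Neumann algebra generated by the $w_j,a,r_k,q_s,x_i$. By (E3), $z_i$ is the projection onto $\ker(1-x_i)$. So $\mathcal A$ contains $z_i$, as well as $m$ and $b$. By (E1) and (E2), $\mathcal A$ commutes with $\ell$.

Equation (E1) gives $v_j^*v_k=\delta_{jk}(1-\ell)$ and $v_j(1-\ell)=v_j$. Consequently $\alpha$ is a normal unital $*$-homomorphism on $\mathcal A$. It fixes each $w_j$, so (E5) gives $\alpha(\mathcal A)\subseteq\mathcal A$. Therefore
$$\pi_t(f)=\ell\,\alpha^t(f),\qquad t\ge0,$$
defines normal unital $*$-homomorphisms $\mathcal A\to\ell M\ell$. They satisfy $\pi_{t+1}=\pi_t\circ\alpha$, $\pi_t(a)=\ell a$ and $\pi_t(w_j)=\ell w_j$.

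Let $s(t),c_i(t),j_k(t)$ be the machine's configuration at time $t$. We claim that
$$\pi_t(q_s)=\delta_{s,s(t)}\,\ell,\qquad \pi_t(x_i)=2^{-c_i(t)}\ell,\qquad \pi_t(r_k)=\ell\,\beta^{j_k(t)}(a). \tag{2}$$
For $t=0$ this is (E4). Suppose it holds at time $t$. By normality, $\pi_t(z_i)$ equals $\ell$ if $c_i(t)=0$, and $0$ otherwise. Also $\pi_t(\beta(r_k))=\ell\beta^{j_k(t)+1}(a)$, since $\ell$ commutes with the $w_j$. Applying $\pi_t$ to (E5) now gives (2) at time $t+1$.

Put $p_j=\ell m\beta^j(a)$. If pointer $k$ is at $j$ at time $t$, then $p_j=\pi_t(mr_k)$, which is a projection below $\ell m$. Applying $\pi_t$ to (E6) at the test times shows that these projections solve every block. By (★), $p_{i_n}=0$ unless machine $n$ halts.

For $f\in\mathcal A$, traciality gives $\tau(\alpha(f))=2\tau((1-\ell)f)$. Hence
$$\tau(f)=\tau(\ell f)+\tfrac12\tau(\alpha(f))=\sum_{t\ge0}2^{-t}\tau(\pi_t(f)). \tag{3}$$
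By (E1), $\tau(m)=1/2$. Taking $f=m$ in (3) gives $\tau(\ell m)=1/4$. Taking $f=b$ gives
$$\tau(b)=\sum_n2^{-t_n}\tau(p_{i_n})\le\Omega .$$

*Part 2.* Let $F$ be a finite, possibly empty, set of halting machines. By (★), all blocks have a common solution $(p_j)$ in some $M_D$, with $p_{i_n}=1$ for $n\in F$ and $p_{i_n}=0$ otherwise.

In $\mathcal R$ choose orthogonal projections $\ell_t$ of trace $2^{-t-1}$, for $t\ge0$. Split each $\ell_t$ into two halves of equal trace. Let $v_j$ be the sum over $t$ of partial isometries from $\ell_{t+1}$ onto the $j$-th half of $\ell_t$. Then $\ell=\ell_0$ and
$$\alpha\Big(\sum_t\ell_t\otimes f_t\Big)=\sum_t\ell_t\otimes f_{t+1}.$$
Construct projections $m_j$ and operators $w_0,w_1$ in the same way in a second copy of $\mathcal R$. In $\mathcal R\,\bar\otimes\,\mathcal R\otimes M_D\cong\mathcal R$ set
$$a=\sum_j1\otimes m_j\otimes p_j,\qquad r_k=\sum_{t,j}\ell_t\otimes m_j\otimes p_{j+j_k(t)},\qquad b=\sum_{n\in F}\ell_{t_n}\otimes m_0\otimes1 .$$
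On $\ell_t$, let $q_s$ and $x_i$ be the scalars $\delta_{s,s(t)}$ and $2^{-c_i(t)}$. On $\ell_t$, let $(z_i,y_i)$ be $(1,0)$ if $c_i(t)=0$, and $\big(0,\,(2-2^{1-c_i(t)})^{-1}\big)$ otherwise.

All variables are contractions. Equations (E1)–(E4) hold by construction. On each $\ell_t$, (E5) is the machine's transition rule, and (E6) holds because $(p_j)$ solves the blocks. Finally $\tau(b)=\sum_{n\in F}2^{-t_n-2}$. ∎

## 4. Linear equations in projections

The next step is a matrix linearization in the style of von Staudt's constructions.

**Proposition 6.** There is a finite system of rational linear equations
$$\sum_{j=1}^Nc_{kj}P_j=c_{k0}\,1,\qquad k=1,\dots,\kappa, \tag{4}$$
with the following properties.

1. In every solution by projections in a matricial algebra, $P_1$ and $P_2$ commute and $\tau((P_1-P_2)^2)\le 2\Omega/3$.
2. In $\mathcal R$ there are solutions by projections of trace $1/3$, with $P_1,P_2$ commuting, for which $\tau((P_1-P_2)^2)$ is zero, or arbitrarily close to $2\Omega/3$.

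*Proof.* Every contraction in a finite von Neumann algebra is the mean of two unitaries. Replace each variable of Proposition 5 by such a mean. Introduce further unitary variables for the identity, for inverses, for all partial products of the monomials that occur, and for $u_*=1-2b$. The system becomes a finite list of equations in unitaries, each of the form
$$uu'=u''\qquad\text{or}\qquad \sum_uc_uu=0 .$$

We encode these by projections. Take $e_1,e_2,e_3$ with $e_1+e_2+e_3=1$. For each unitary variable $u$, including $1$, and each pair $i<j$, take projections $g,\bar g,\hat g$ depending on $(u,i,j)$. Write $e=e_i+e_j$ and $Z^{ij}_u=2g-e$, and impose
$$g+\bar g=e,\qquad 2\hat g-e=\tfrac35Z^{ij}_u+\tfrac45(e_i-e_j). \tag{5}$$
For each product equation $uu'=u''$, including $u1=u$ and $1u=u$ for every $u$, take a new projection $f$ and impose
$$3f=1+Z^{12}_u+Z^{23}_{u'}+Z^{13}_{u''}. \tag{6}$$
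For each linear equation impose $\sum_uc_uZ^{12}_u=0$. Let $P_1,P_2$ be the projections $g$ belonging to $(1,1,2)$ and $(u_*,1,2)$.

*Part 1.* The first equation of (5) makes $Z^{ij}_u$ a self-adjoint unitary in $eMe$. Squaring the second shows that it anticommutes with $e_i-e_j$. Thus $Z^{ij}_u=U^{ij}_u+(U^{ij}_u)^*$, where $U^{ij}_u$ is a partial isometry from $e_j$ onto $e_i$. In particular $\tau(e_i)=1/3$.

Write (6) as $3f=1+S$. Then $f^2=f$ means $S^2=S+2$, whose $(1,3)$ block is
$$U^{12}_uU^{23}_{u'}=U^{13}_{u''}.$$
Put $A=U^{12}_1$, $B=U^{23}_1$ and $\tilde u=U^{12}_uA^*$, a unitary in $e_1Me_1$. The equations for $u1=u$ and $1u=u$ give $U^{13}_u=\tilde uAB$ and $U^{23}_u=A^*\tilde uAB$. It follows that the $\tilde u$ satisfy all the product and linear equations, with $\tilde 1=e_1$.

By Proposition 5 in the corner $e_1Me_1$, we have $\tilde u_*=e_1-2b$ for a projection $b$ with $3\tau(b)\le\Omega$. Direct multiplication shows that $P_1$ and $P_2$ commute and that $(P_1-P_2)^2=b+A^*bA$.

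*Part 2.* Given a unitary solution in $\mathcal R$, work in $M_3\otimes\mathcal R$ with matrix units $E_{ij}$. Set $e_i=E_{ii}\otimes1$ and $Z^{ij}_u=E_{ij}\otimes u+E_{ji}\otimes u^*$. Then (5) and (6) define projections of trace $1/3$, and all equations hold. The last computation of Part 1 and Proposition 5 give the required values. ∎

**Proof of Theorem 3.** For $\mu\in\mathbb N$, the expression
$$\tau\big((P_1-P_2)^2\big)-\mu\sum_k\tau\Big(\big(\textstyle\sum_jc_{kj}P_j-c_{k0}\big)^2\Big)$$
is a rational affine function on $C_N$. Its maximum is at least $2\Omega/3$, by approximating the solutions in $\mathcal R$ with matrices. As $\mu\to\infty$, the sum of squares tends to zero along near-maximizers, so their ultraproduct solves (4). Hence the maxima decrease to $2\Omega/3$. Computing them would contradict Lemma 4. ∎

## 5. An entropic test

Let $X=(J,S)$ take values in $\mathcal X=\{1,\dots,N\}\times\{1,2,3\}$. Put
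$$\gamma_k(j,s)=c_{kj}\mathbf 1[s=1]-c_{k0}/N,$$
rescaling the equations so that $|\gamma_k|\le1$. If each $(P_{j,s})_s$ is a PVM, then the projections $P_j=P_{j,1}$ satisfy (4) exactly when $\sum_x\gamma_k(x)P_x=0$ for all $k$.

Define two channel outputs from $X$:

- $W=(k,\xi)$, where $k$ is uniform on $\{1,\dots,\kappa\}$ and independent of $X$, and $\xi\in\{\pm1\}$ has conditional mean $\gamma_k(X)$;
- $V=\mathbf 1[S=1]$ if $J\in\{1,2\}$, and $V=\bot$ otherwise.

For a classical–quantum state $\omega_{XT}$, with an arbitrary distribution of $X$, define
$$\delta(\omega)=\big[\log2\kappa-H(W|T)\big]+\big[\log N-H(J|T)\big]+H(X|JT).$$
All three terms are nonnegative.

Call $\omega$ *flat* if $X$ is uniform and $\rho_x=3P_x/D$, where $D=\dim T$ and each $(P_{j,s})_s$ is a PVM of three projections of rank $D/3$. Put
$$\eta_0=h(2/N),\qquad \eta_1=\eta_0+\frac{4\Omega}{3N}.$$

**Proposition 7.**

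1. If $\delta(\omega_n)\to0$, every limit point of $H(V|T)_{\omega_n}$ lies in $[\eta_0,\eta_1]$.
2. For $i=0,1$ there are flat states with $\delta\to0$ and $H(V|T)\to\eta_i$.

*Proof of Part 1.* Pass to a subsequence along which $H(V|T)$ converges, and suppress the index $n$. Write
$$\omega=\frac1N\sum_x|x\rangle\langle x|\otimes\sigma_x,\qquad \rho=\omega_T,\qquad r=\sqrt\rho,\qquad \bar\sigma_j=\sum_s\sigma_{j,s}.$$
The first two terms of $\delta$ are the relative entropies of $\omega_{WT}$ and $\omega_{JT}$ with respect to the uniform distribution tensored with $\rho$. Pinsker's inequality gives
$$\Big\|\sum_x\gamma_k(x)\sigma_x\Big\|_1\to0,\qquad\|\bar\sigma_j-\rho\|_1\to0. \tag{7}$$
Since $V$ determines whether $J\in\{1,2\}$, (7) and continuity give $\lim H(V|T)\ge\eta_0$. We prove the upper bound in three steps.

*Step 1: measurements that almost commute with $r$.* For each $j$ choose a POVM $(M_{j,s})_s$ with $\sigma_{j,s}=\bar\sigma_j^{1/2}M_{j,s}\bar\sigma_j^{1/2}$. By (7) and Powers–Størmer,
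$$\|\sigma_x-rM_xr\|_1\to0. \tag{8}$$
Since $H(X|JT)\to0$, the guessing bound provides POVMs $(L_{j,s})_s$ with $\sum_s\operatorname{tr}\sigma_{j,s}L_{j,s}\to1$ for each $j$.

The form $\langle y,z\rangle=\operatorname{tr}(y^*rzr)$ is positive semidefinite, and every POVM satisfies $\sum_s\langle L_s,L_s\rangle\le1$. By (8), $\sum_s\langle M_{j,s},L_{j,s}\rangle\to1$. Cauchy–Schwarz then gives $\sum_s\langle M_{j,s},M_{j,s}\rangle\to1$. Therefore
$$\sum_s\|[r,M_{j,s}]\|_2^2\le2-2\sum_s\langle M_{j,s},M_{j,s}\rangle\to0. \tag{9}$$

*Step 2: passage to a trace.* We use the spectral slicing idea of Connes, familiar from almost synchronous correlations [21]. Let $\mathcal C$ be the $C^*$-algebra of bounded sequences $y$ of operators with $\|[r,y]\|_2\to0$. By (9) it contains every $M_x$.

Let $\lambda_1\ge\dots\ge\lambda_D$ be the eigenvalues of $\rho$, and put $\lambda_{D+1}=0$. Let $\Pi_k$ project onto the first $k$ eigenvectors. Give $\bigoplus_k\Pi_kM_D\Pi_k$ the tracial state
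$$(y_k)_k\mapsto\sum_k(\lambda_k-\lambda_{k+1})\operatorname{tr}y_k .$$
Let $(M,\tau)$ be the ultraproduct of these algebras along a free ultrafilter. Subsequent limits are taken along it.

The compressions $y\mapsto(\Pi_ky\Pi_k)_k$ induce a unital $*$-preserving linear map $\phi:\mathcal C\to M$ with $\tau(\phi(y))=\lim\operatorname{tr}\rho y$. For $y\in\mathcal C$,
$$\sum_k(\lambda_k-\lambda_{k+1})\|(1-\Pi_k)y\Pi_k\|_2^2=\sum_{i>j}(\lambda_j-\lambda_i)|y_{ij}|^2\le\|ry-yr\|_2\,\|ry+yr\|_2\to0 .$$
Thus $\phi$ is multiplicative. Put $P_x=\phi(M_x)$. By (8) and (9),
$$\lim\operatorname{tr}(\sigma_xy)=\lim\operatorname{tr}(rM_xry)=\tau(P_x\phi(y))\qquad(y\in\mathcal C). \tag{10}$$

Taking $y=M_x$ gives $\sum_s\tau(P_{j,s}^2)=1$. By faithfulness, each POVM $(P_{j,s})_s$ is a PVM. Taking $y=\sum_x\gamma_k(x)M_x$ and using (7) gives $\tau(\phi(y)^2)=0$. Hence the projections $P_j=P_{j,1}$ solve (4). By Proposition 6, $P_1,P_2$ commute and $\tau((P_1-P_2)^2)\le2\Omega/3$.

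*Step 3: bounding the entropy.* Let $y=M_{1,1}+M_{2,1}-1$. Measure $T$ with the POVM $(y_+,y_-,1-|y|)$ and call the outcome $O$. Its image under $\phi$ is
$$(E_1,E_2,E_3)=\big(P_1P_2,\ (1-P_1)(1-P_2),\ (P_1-P_2)^2\big).$$
By (10), the law of $(X,O)$ converges to $\tau(P_xE_o)/N$. Under this limit law, $J$ is uniform and independent of $O$. Given $J\in\{1,2\}$, the bit $V$ is determined when $O\in\{1,2\}$ and is fair when $O=3$. By data processing,
$$\lim H(V|T)\le\lim H(V|O)=h(2/N)+\frac2N\,\tau\big((P_1-P_2)^2\big)\le\eta_1 .$$

*Proof of Part 2.* Take a solution from Proposition 6(2). Approximate it in the tracial $2$-norm by projections of trace exactly $1/3$ in the subalgebras $M_3\otimes M_{2^n}$. Complete each projection to a PVM of equal ranks, and form the corresponding flat state.

The last two terms of $\delta$ vanish. The first tends to zero by continuity, because (4) holds in the limit. For a flat state,
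$$H(V|T)=h(2/N)+\frac2N\,\tau\Big(h\big(\tfrac12(P_1+P_2)\big)\Big),$$
with $\tau$ the normalized trace. This expression is continuous in the tracial $2$-norm. For commuting projections, $h(\frac12(P_1+P_2))=(P_1-P_2)^2$. A diagonal sequence gives both claims. ∎

## 6. Proof of Theorem 1

Let $X$ be uniform on $\mathcal X$. Choose one of seven modes uniformly and independently. The side information $Z$ consists of the mode and the output listed below, where a dash denotes a constant.

| Mode | 1 | 2 | 3 | 4 | 5 | 6 | 7 |
|---|---|---|---|---|---|---|---|
| Target $Y$ | $X$ | $X$ | $X$ | $X$ | – | – | – |
| Side output | $W$ | $J$ | $J$ | $V$ | – | – | $V$ |

All probabilities are rational. Taking traces in Proposition 6(2) shows that $\sum_x\gamma_k(x)=0$, so $W$ is uniform. For any output $U$ generated from $X$, we have $I(X;T|U)=I(X;T)-I(U;T)$. Writing $I_U=I(U;T)$, we obtain
$$\begin{aligned}
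\delta&=\log3-I_X+I_W+2I_J,\\
7\,I(Y;T|Z)&=4I_X-I_W-2I_J-I_V,\\
7\,I(X;T|Z)&=7I_X-I_W-2I_J-2I_V .
\end{aligned}$$
Consequently every representation satisfies
$$I(Y;T|Z)=\tfrac12I(X;T|Z)+\frac{\log3-\delta}{14}. \tag{11}$$
Thus $\mathrm{IB}(R)\le\Lambda(R):=R/2+(\log3)/14$.

If $\delta\to0$, then $I_W,I_J\to0$ and $I_X\to\log3$. Hence
$$I(X;T|Z)=\log3-\tfrac27\big(H(V)-H(V|T)\big)+o(1).$$
Here $H(V)=h(2/N)+\frac2Nh(1/3)$. The values $\eta_0,\eta_1$ of $H(V|T)$ therefore correspond to the rates
$$R_0=\log3-\frac{4\,h(1/3)}{7N},\qquad R_1=R_0+\frac{8\,\Omega}{21N}.$$

We claim that
$$\mathrm{IB}(R)=\Lambda(R)\iff R\in[R_0,R_1]. \tag{12}$$
If equality holds at $R$, then by (11) an optimizing sequence has $\delta\to0$ and $I(X;T|Z)\to R$. Proposition 7(1) gives $R\in[R_0,R_1]$. Conversely, $\mathrm{IB}$ is concave by time sharing, hence continuous on $(0,\infty)$. Proposition 7(2) gives equality at $R_0$ and $R_1$, and concavity gives it between them. Statement 1 now follows from Lemma 4.

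If $\mathrm{IB}$ were computable, we could enumerate the rationals $R>R_0$ with $\mathrm{IB}(R)<\Lambda(R)$. By (12) these are exactly the rationals above $R_1$. This contradicts Lemma 4 and proves statement 2.

Finally, $\mathrm{IB}^D(R)$ is approximable from above, uniformly in $D$ and rational $R$. To see this, search finer and finer nets of representations, relaxing the constraint and the objective by the continuity error. A computable bound $D(k)$ would give $\mathrm{IB}(R)=\inf_k\big(\mathrm{IB}^{D(k)}(R)+1/k\big)$, which permits the same enumeration. This proves statement 3. ∎

## 7. Proof of Theorem 2

### A common reduction

For $\mu\in\mathbb N$, let $G$ be the output that equals $V$, $W$ or $J$ with probabilities proportional to $1,\mu,2\mu$, together with a flag saying which. Its alphabet $\mathcal G$ does not depend on $\mu$. Put
$$\theta=\frac{\mu}{1+3\mu},\qquad \Delta_\mu(\omega)=H(G|T)-\theta H(X|T).$$
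Let $\Delta_\mu$ be the supremum over all classical–quantum states, and $\Delta^\flat_\mu$ the supremum over flat ones.

**Lemma 8.** No computable double sequence $u_{\mu,k}$ satisfies $\Delta_\mu^\flat\le\inf_ku_{\mu,k}\le\Delta_\mu$ for all $\mu$.

*Proof.* Since $H(X|JT)=H(X|T)-H(J|T)$, we have
$$H(V|T)-\mu\,\delta(\omega)=(1+3\mu)\Delta_\mu(\omega)+C_\mu$$
for a computable sequence $C_\mu$. By Proposition 7(2), the supremum of the left side over flat states is at least $\eta_1$. Near-maximizers over all states have $\delta=O(1/\mu)$. By Proposition 7(1), the unrestricted supremum therefore tends to $\eta_1$. A sequence as in the statement would give
$$\eta_1=\inf_{\mu,k}\big[(1+3\mu)u_{\mu,k}+C_\mu\big],$$
contradicting Lemma 4. ∎

For the two capacities, let $X^\circ$ equal $X$ with probability $\theta$ and an erasure symbol otherwise. Put
$$\Delta'=\sup_\omega\big[H(G|T)-H(X^\circ|T)\big]=\Delta_\mu-h(\theta).$$
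A classical channel $p(u|x)$ has the dilation
$$|x\rangle\mapsto\sum_u\sqrt{p(u|x)}\,|u\rangle_A|x,u\rangle_B .$$
After $B$ is traced out, the output depends only on the dephased input, also in the presence of $T$. Let $\Gamma_1,\Gamma_2:\mathbb C^{\mathcal X}\to A\otimes B$ be these dilations for $X^\circ$ and $G$ respectively. Pad them so that $\dim A=\dim B=m$, independently of $\mu$.

### Entangling capacity

By [4], the asymptotic rate at which a bipartite unitary generates entanglement equals the supremum of its single-use entanglement gain, over pure states with arbitrary finite local ancillas. It also satisfies $E(U^{\otimes n})=nE(U)$. If $\tilde A$ is Alice's register and $T$ her ancilla, the formula reads
$$E(U)=\sup_\rho g(\rho),\qquad g(\rho)=H(\tilde A|T)_{U\rho U^*}-H(\tilde A|T)_\rho .$$
Here $\rho$ is any state on the gate's registers and $T$. Bob's ancilla purifies it.

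Let $\Pi=\Gamma_1\Gamma_1^*$. Choose a unitary $U_0$ on $AB$, with algebraic entries, such that $U_0\Gamma_1=\Gamma_2$. Give Alice and Bob additional $d$-dimensional registers $K_A$ and $K_B$, and define
$$U_d=U_0\Pi\otimes\mathrm{SWAP}+U_0(1-\Pi)\otimes1 .$$
The swap rewards inputs in the range of $\Pi$. We claim that
$$\inf_d\big[E(U_d)-2\log d\big]=\Delta'. \tag{13}$$

For the lower bound, apply $\Gamma_1$ to a state $\omega_{XT}$. Maximally entangle $K_A$ and $K_B$ with fresh local ancillas. The gain is $H(G|T)-H(X^\circ|T)+2\log d$.

For the upper bound, first let $\rho'$ be supported on $\Pi$. Then $U_d$ acts as $U_0$ followed by the swap. The first step gains $H(G|K_AT)-H(X^\circ|K_AT)\le\Delta'$. The second gains $H(K_B|AT)-H(K_A|AT)\le2\log d$. Thus $g(\rho')\le\Delta'+2\log d$.

For general $\rho$, put $\epsilon=\operatorname{tr}(1-\Pi)\rho$ and $\rho'=\Pi\rho\Pi/(1-\epsilon)$. If $\epsilon=1$, take any $\rho'$ supported on $\Pi$. Write $g=g_1+g_2$, where $g_1$ is the change in $H(K_A|T)$ and $g_2$ the change in $H(A|K_AT)$.

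Tracing out $AB$ removes the cross terms between $\Pi$ and $1-\Pi$, both before and after the gate. On the branch $1-\Pi$, the state of $K_AT$ does not change. The conditional entropy of a binary mixture exceeds the average of the conditional entropies by an amount between $0$ and $h(\epsilon)$. Hence
$$g_1(\rho)\le(1-\epsilon)g_1(\rho')+h(\epsilon).$$
Gentle measurement gives $\|\rho-\rho'\|_1\le2\sqrt\epsilon$. With continuity and $|g_2|\le2\log m$, this yields
$$g_2(\rho)\le(1-\epsilon)g_2(\rho')+f(\epsilon),$$
where $f$ is bounded, tends to zero at zero, and *does not depend on $d$*. Therefore
$$E(U_d)-2\log d\le\Delta'+\sup_{0\le\epsilon\le1}\big[h(\epsilon)+f(\epsilon)+\epsilon|\Delta'|-2\epsilon\log d\big].$$
The supremum tends to zero as $d\to\infty$, which proves (13).

By Lemma 8, $E$ is uncomputable. An algorithm with additive error $1$, applied to $U^{\otimes n}$, would give $E(U)$ within $1/n$. So no such algorithm exists either.

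### Capacity with symmetric side channels

For a channel $\mathcal N$ and a state $\rho$ on its input and $T$, put
$$\mathcal D(\rho)=H(\text{output}|T)-H(\text{environment}|T).$$
Smith, Smolin and Winter [5] prove that $Q_{\rm ss}$ is additive and that
$$Q_{\rm ss}(\mathcal N)=\sup\tfrac12\big[I(R\rangle\,\text{output}\,T)+I(R\rangle\,\text{output}\,T')\big],$$
where the supremum is over pure states on the input and $RTT'$, and $I(R\rangle C)=-H(R|C)$. By purity, this is
$$Q_{\rm ss}(\mathcal N)=\sup_{\rho}\tfrac12\big[\mathcal D(\rho_{\mathrm{in},T})+\mathcal D(\rho_{\mathrm{in},T'})\big], \tag{14}$$
over all states on the input and $TT'$.

Let the input be $X$ together with a key register $K$ of dimension $m^2$. To *encrypt $B$* means to apply to $B$ one of the $m^2$ Weyl operators, controlled by $K$. For rational $\nu\in(0,1)$, define $\mathcal N_\nu$ by the following four branches. The branch is announced to both the receiver and the environment.

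| Probability | Operation | Receiver gets | Environment gets |
|---|---|---|---|
| $(1-\nu)/2$ | none | $K,X$ | nothing |
| $(1-\nu)/2$ | none | $K$ | $X$ |
| $\nu/2$ | apply $\Gamma_2$, encrypt $B$ | $K,A$ | $B$ |
| $\nu/2$ | apply $\Gamma_1$, encrypt $B$ | $K$ | $A,B$ |

The dimensions depend on neither $\mu$ nor $\nu$. The entropies of the flags cancel, so
$$\mathcal D(\rho)=\frac{1-\nu}{2}\big[H(K|XT)+H(K|T)\big]+\nu\,\mathcal D_1(\rho),$$
where $\mathcal D_1$ is the average over the last two branches.

Let $\rho^\circ=(1_K/m^2)\otimes\rho_{XT}$. On this input, the encrypted $B$ is maximally mixed and independent of $AT$ once $K$ is traced out. Likewise, $K$ is maximally mixed and independent of $AT$ once $B$ is traced out. Hence
$$\mathcal D_1(\rho^\circ)=2\log m-\log m+\tfrac12\big[H(G|T)-H(X^\circ|T)\big].$$
Put $c=\Delta'/2-\log m$.

For a lower bound in (14), take $K$ maximally mixed and independent, $X$ classical, and $T,T'$ two conditionally independent copies of a near-optimal auxiliary system. This gives $Q_{\rm ss}(\mathcal N_\nu)\ge2\log m+\nu c$.

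For an upper bound, let $\zeta=2\log m-H(K|XT)$, which is the relative entropy of $\rho$ with respect to $\rho^\circ$. Pinsker's inequality and continuity give $\mathcal D_1(\rho)\le\mathcal D_1(\rho^\circ)+f(\zeta)$, where $f$ is bounded, tends to zero at zero, and is independent of $\nu$ and $T$. Using $H(K|T)\le2\log m$, we obtain
$$c\le\frac{Q_{\rm ss}(\mathcal N_\nu)-2\log m}{\nu}\le c+\sup_{\zeta\ge0}\Big[f(\zeta)-\frac{1-\nu}{2\nu}\,\zeta\Big].$$
The supremum tends to zero as $\nu\to0$. Taking $\nu=1/k$, Lemma 8 shows that $Q_{\rm ss}$ is uncomputable at fixed dimensions. Additivity excludes additive error $1$ when dimensions vary.

### Privacy funnel

Let $X$ be uniform and put
$$\mathrm{PF}(t)=\inf\{I(G;T):I(X;T)\ge t\},\qquad 0\le t\le H(X).$$
Since $\mathrm{PF}$ is nondecreasing, its values on a fine grid approximate
$$\sup_t[\theta t-\mathrm{PF}(t)]=\sup_T[\theta I(X;T)-I(G;T)].$$
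Up to a computable constant, this is the supremum of $\Delta_\mu(\omega)$ over states with $X$ uniform. That supremum lies in $[\Delta^\flat_\mu,\Delta_\mu]$, so Lemma 8 applies.

The definition in [7] uses $I(X';T)$ in the constraint, where $X'$ purifies the input of a quantum channel $X\to T$. The same conclusion holds. If $F$ is that channel's environment, concavity of entropy gives
$$I(X';T)=H(X)+H(T)-H(F)\le H(X)+I(X;T).$$
Equality holds when the state of $F$ does not depend on $x$.

Every flat state can be realized in this way. Map $|x\rangle$ to $\psi_x\otimes\Phi_x$, where $\psi_x\in T\otimes\mathbb C^{D/3}$ purifies $\rho_x$, and the $\Phi_x$ are orthonormal maximally entangled states split between output and environment. The corresponding supremum, after a computable shift, again lies in $[\Delta^\flat_\mu,\Delta_\mu]$.

### Intrinsic information

For a distribution of $(A,B,X)$, the quantum intrinsic information [14] is $\inf I(A;B|T)$ over channels $X\to T$.

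Let $X$ be uniform. With probability $\theta/(1+\theta)$ set $A=B=X$. Otherwise let $A$ be uniform on $\mathcal G$, viewed as a cyclic group, and independent of everything else, and set $B=A+G$. Append the choice of branch to both $A$ and $B$. Then
$$I(A;B|T)=h\Big(\frac{\theta}{1+\theta}\Big)+\frac{\log|\mathcal G|-\Delta_\mu(\omega)}{1+\theta}.$$
Computing the infimum would again compute the supremum of $\Delta_\mu(\omega)$ with $X$ uniform, contrary to Lemma 8. This completes the proof of Theorem 2. ∎
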